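# The cyclotomic μ-invariant of an elliptic curve vanishes for almost all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/\mathbb Q$ be any elliptic curve. We prove that its analytic and algebraic $\mu$-invariants over the cyclotomic $\mathbb Z_p$-extension vanish for all but finitely many primes $p$, ordinary or supersingular. This establishes, for almost all $p$, the $\mu=0$ conjectures of Greenberg and of Perrin-Riou and Pollack, and Conjecture A of Coates and Sujatha over $\mathbb Q$. The main step is square-root cancellation, on average, in sums of modular symbols over Teichmüller cosets. We deduce it from a decorrelation estimate for $p$-adic horocycles, proved with a projection inequality in $(\mathbb Z/p^2)^3$.

## 1. Introduction

Let $E/\mathbb Q$ be an elliptic curve of conductor $N$, and let $p\ge5$ be a prime of good reduction. Let $\mathbb Q_\infty=\bigcup_m\mathbb Q_m$ be the cyclotomic $\mathbb Z_p$-extension, with Iwasawa algebra $\Lambda$.

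If $p$ is ordinary, we have the $p$-adic $L$-function $L_p$ and the Pontryagin dual $\mathfrak X_p$ of $\mathrm{Sel}_{p^\infty}(E/\mathbb Q_\infty)$. If $p$ is supersingular, we have Pollack's functions $L_p^\pm$ and the duals $\mathfrak X_p^\pm$ of Kobayashi's signed Selmer groups. Their $\mu$-invariants govern the exponential growth of Tate–Shafarevich groups in the tower.

T. and V. Dokchitser [DD] computed the exponential growth that is forced by an isogeny. The central conjectures say that isogenies are the only source of a positive $\mu$-invariant. Greenberg [Gr, Conj. 1.11] predicts $\mu=0$ at ordinary $p$ when $E[p]$ is irreducible, which is the case for all large $p$. Perrin-Riou [PR, Conj. 7.1] and Pollack [Po, Conj. 6.3] predict $\mu^\pm=0$ at supersingular $p$. These are the analogues for elliptic curves of the Ferrero–Washington theorem [FW].

### Previous results

- For reducible $E[p]$, Greenberg and Vatsal [GV] proved $\mu=0$ under a parity condition. Lin and Yin [LY] have announced the general reducible case. For a given $E$, these results concern finitely many primes.
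- If $L(E,1)\ne0$, the interpolation formula gives $\mu=0$ for all large $p$ with $a_p\neq1$.
- For general $E$, Chakravarthy [Cha] proved $\mu\le1$ for all but finitely many ordinary $p$.
- Gajek-Leonard [GL] proved $\mu^\pm\le1$ for all but finitely many supersingular $p$ with a prescribed value of $\lambda^\pm$.

To my knowledge, $\mu=0$ for all large $p$ was not known for any curve with $L(E,1)=0$.

### New results

**Theorem A.** *For every elliptic curve $E/\mathbb Q$ there is $p_0(E)$ such that, for every prime $p>p_0(E)$:*

1. *if $p$ is ordinary, then $\mu(L_p)=\mu(\mathfrak X_p)=0$;*
2. *if $p$ is supersingular, then $\mu(L_p^\pm)=\mu(\mathfrak X_p^\pm)=0$ for both signs.*

*The corresponding $\lambda$-invariants are less than $p^C$, for an absolute constant $C$.*

There is no hypothesis on the rank, on Ш, or on complex multiplication. The theorem leaves the conjectures open at the finitely many primes $p\le p_0(E)$.

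**Corollary B.** *For all but finitely many $p$, the following hold.*

1. *The dual fine Selmer group of $E/\mathbb Q_\infty$ is finitely generated over $\mathbb Z_p$, as predicted by [CS, Conjecture A].*
2. *If $p$ is ordinary, the order of $\text{Ш}(E/\mathbb Q_m)[p]$ is bounded as $m\to\infty$.*
3. *Suppose that each $\text{Ш}(E/\mathbb Q_m)[p^\infty]$ is finite, of order $p^{e_m}$. Then $e_m=O(m)$ if $p$ is ordinary, and $e_m=\frac{p}{p^2-1}\,p^m+O(m)$ if $p$ is supersingular.*

Thus the supersingular growth rate that Kurihara [Ku] found under rank zero hypotheses holds in every rank.

Theorem A follows from a statement about modular symbols. Let $f(\tau)=\sum a_me(m\tau)$ be the newform of $E$, where $e(\tau)=e^{2\pi i\tau}$. Then $|a_m|\le d(m)\sqrt m$, with $d$ the divisor function. Put
$$\langle r\rangle=2\pi\int_0^\infty f(r+iy)\,dy\qquad(r\in\mathbb Q/\mathbb Z).$$
Let $\Omega$ be the real Néron period. By the Manin–Drinfeld theorem there is an integer $D\ge1$ such that $D\,\mathrm{Re}\langle r\rangle/\Omega\in\mathbb Z$ for all $r$.

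Let $H\subset\mathbb Z_p^\times$ be the group of $(p-1)$st roots of unity, and identify $\mathbb Q_p/\mathbb Z_p$ with $\mathbb Z[1/p]/\mathbb Z$. For $b\in\mathbb Z_p^\times$ define
$$\Theta_n(b)=\sum_{\eta\in H}\Big\langle\frac{\eta b}{p^n}\Big\rangle,\qquad \theta_n(b)=\frac D\Omega\,\Theta_n(b).$$
Since $-1\in H$ and $\langle-r\rangle=\overline{\langle r\rangle}$, each $\theta_n(b)$ is an integer. We write $\mathbb E$ for a uniform average.

**Theorem C.** *There is an absolute constant $n_0$ such that, for every $E$, every $n\ge n_0$, and all $p$ sufficiently large in terms of $E$ and $n$, the function $\theta_n$ is not constant modulo $p$.*

**Theorem D.** *For each $\varepsilon>0$ there is $n_1(\varepsilon)$ such that, for $n\ge n_1(\varepsilon)$,*
$$\mathbb E_{b\in\mathbb Z_p^\times}\,\Theta_n(b)^2\ll_{E,n,\varepsilon}p^{1+\varepsilon}.$$
*Consequently $\mathbb E_\chi|L(E,\chi,1)|^2\ll_{E,n,\varepsilon}p^\varepsilon$, where $\chi$ runs over the characters of conductor $p^n$ and $p$-power order.*

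This is the Lindelöf bound on average over a single Galois orbit. The opposite regime, with $p$ fixed and $n\to\infty$, is studied in [BBMM] using methods from [BM].

### Method

For fixed $n$ one trivially has $\theta_n(b)\ll p\log p$, which just fails to exclude divisibility by $p$. Comparing size with divisibility in this way is the idea of [Cha]. By Theorem D, if $\theta_n$ were constant modulo $p$, it would be constant outside a set of density $O(p^{-1+\varepsilon})$. In §6 we show that $\theta_n$ correlates too strongly with a Gauss period for this to happen.

Theorem D requires a power saving in the correlation between $f(b/p^n+iy)$ and $f(\eta b/p^n+iy)$. This is a quantitative problem of Ratner type. Ratner's theorem was applied to anticyclotomic $\mu$-invariants by Vatsal [Va].

We follow the general scheme of Lindenstrauss–Mohammadi–Wang [LMW] and Bénard–He [BH]: initial separation, growth of dimension through projections, and a spectral gap. Section 3 is inspired by the multislicing of [BH]. We use no results from those papers, since we need uniformity in $p$, and the large residue field permits a short direct proof.

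**Conventions.** We write $q=p^n$. Implied constants may depend on $E$, $n$, $\varepsilon$ and the auxiliary integers $A,R$, but never on $p$ or $\eta$. We may assume that $p$ is large in terms of these parameters. The thresholds $R_0,m_0,k_*,n_0,n_1,n_2$ depend on neither $E$ nor $p$.

## 2. Few roots of unity are close to rational numbers

Let $R>A\ge1$ be integers. Call $\eta\in\mathbb Z_p^\times$ **$(A,R)$-generic** if
$$r\equiv\eta s\pmod{p^R},\quad r,s\in\mathbb Z,\quad |r|,|s|\le p^A\quad\Longrightarrow\quad r=s=0 .$$
This property persists when $R$ increases.

**Lemma 2.1.** *Given $A$ and $\varepsilon>0$, there is $R_0=R_0(A,\varepsilon)>A$ such that all but $O_{A,\varepsilon}(p^\varepsilon)$ elements of $H$ are $(A,R_0)$-generic.*

*Proof.* We use a product-set estimate of the type introduced in [BKS], with an argument following [Ci]. Let $\mathcal X,\mathcal Y$ be finite sets of positive rationals. Suppose that every numerator and denominator occurring in $\mathcal X$, $\mathcal Y$ or $\mathcal X\mathcal Y$ has at most $\delta$ divisors. Then
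$$|\mathcal X||\mathcal Y|\le\delta^6|\mathcal X\mathcal Y|.\tag{2.1}$$

To see this, let $n_{r,s}$ count the pairs of reduced fractions $(a/a',b/b')\in\mathcal X\times\mathcal Y$ with $\gcd(a,b')=r$ and $\gcd(a',b)=s$. The product of such a pair has reduced numerator $(a/r)(b/s)$ and denominator $(a'/s)(b'/r)$. Hence $n_{r,s}\le\delta^2|\mathcal X\mathcal Y|$.

Also $n_{r,s}\le|\mathcal X_{r,s}||\mathcal Y_{s,r}|$, where $\mathcal X_{r,s}=\{a/a'\in\mathcal X:r\mid a,\ s\mid a'\}$. We have $\sum_{r,s}|\mathcal X_{r,s}|\le\delta^2|\mathcal X|$, and likewise for $\mathcal Y$. Take the geometric mean of the two bounds for $n_{r,s}$ and apply Cauchy–Schwarz:
$$|\mathcal X||\mathcal Y|=\sum_{r,s} n_{r,s}\le\delta^3\big(|\mathcal X\mathcal Y||\mathcal X||\mathcal Y|\big)^{1/2}.$$
This proves (2.1).

Now fix an integer $m\ge2/\varepsilon$ and put $R_0=(2m+1)A+1$. Let $\mathcal S$ be the set of fractions $r/s$, with $1\le r,s\le p^A$ and $p\nmid rs$, that are congruent modulo $p^{2mA+1}$ to an element of $H$.

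If $\eta\in H$ is not generic, a witnessing pair satisfies $rs\neq0$ and $v_p(r)=v_p(s)\le A$. So one of $\pm\eta$ is congruent modulo $p^{2mA+1}$ to an element of $\mathcal S$. There are therefore at most $2|\mathcal S|$ such $\eta$.

Distinct elements of the $m$-fold product set $\mathcal S^m$ are incongruent modulo $p^{2mA+1}$. Since $H$ is a group, $|\mathcal S^m|\le p-1$. Repeated use of (2.1) and the divisor bound gives $|\mathcal S|^m\ll_{A,m}p^2$. ∎

## 3. Flattening

Put $G=\mathrm{PGL}_2(\mathbb Q_p)$, $K=K_0=\mathrm{PGL}_2(\mathbb Z_p)$ and $K_r=\ker(K\to\mathrm{PGL}_2(\mathbb Z/p^r))$. Write
$$\varpi=\begin{pmatrix}p&0\\0&1\end{pmatrix},\qquad u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad\Delta(g)=(g,g).$$

### 3.1. A projection inequality

Let $V=M_2(\mathbb Z/p^2)/\text{scalars}$, a group of order $p^6$, and let $\bar V=V/pV$. For each $t\in\mathbb P^1(\mathbb F_p)$ choose $k_t\in K$ carrying the first coordinate line to $t$, and put
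$$B_t=k_t\left\{\begin{pmatrix}pa&b\\0&pd\end{pmatrix}:a,b,d\in\mathbb Z/p^2\right\}k_t^{-1}\subset V.$$
This subgroup has order $p^3$. Its image $\ell_t$ in $\bar V$ is the line spanned by a nilpotent matrix with kernel $t$. Under $pV\cong\bar V$, the subgroup $\mathfrak b_t=B_t\cap pV$ is the plane of matrices preserving $t$.

A nonscalar matrix has at most two eigenlines. This gives two properties:

- **(P1)** A nonzero element of $pV$ lies in at most two of the $\mathfrak b_t$.
- **(P2)** A nonzero linear form on $\bar V$ vanishes on at most two of the $\ell_t$.

For (P2), write the form as $\mathrm{tr}(Z\,\cdot)$ with $Z\ne0$ of trace zero. It vanishes on $\ell_t$ exactly when $Z$ preserves $t$.

For a function $\nu$ on a finite set, $\nu(C)$ denotes its sum over a subset $C$.

**Lemma 3.1.** *Let $\nu:V\to\mathbb R_{\ge0}$. For a subgroup $B\subset V$ put $S(B)=\sum_{C\in V/B}\nu(C)^{3/2}$. Then*
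$$\mathbb E_t\,S(B_t)\le4\,S(V)^{1/3}\Big(S(0)^{2/3}+p^{-1/2}S(pV)^{2/3}\Big).$$

*Proof.* All norms in this proof use counting measure.

*Step 1.* Let $m_t$ and $M$ be nonnegative functions on $\bar V$ with $\mathbb E_t\,m_t(c)^3\le M(c)^3$ for every $c$. We claim that
$$Q(m):=\mathbb E_t\sum_{L\in\bar V/\ell_t}m_t(L)^{3/2}\le\sqrt3\,\|M\|_1^{1/2}\|M\|_{3/2}.\tag{3.1}$$
Points with $M(c)=0$ may be omitted. Hölder's inequality gives
$$m_t(L)^{3/2}\le M(L)^{1/2}\sum_{c\in L}m_t(c)^{3/2}M(c)^{-1/2}.$$
Applying Cauchy–Schwarz first in $t$ and then in $c$, we obtain
$$Q(m)\le\sum_cM(c)\big(\mathbb E_tM(c+\ell_t)\big)^{1/2}\le\|M\|_1^{1/2}\Big(\mathbb E_t\sum_{L\in\bar V/\ell_t}M(L)^2\Big)^{1/2}.$$
By Parseval, $\sum_LM(L)^2=p^{-2}\sum_{\xi\perp\ell_t}|\widehat M(\xi)|^2$. By (P2), the average of this over $t$ is at most $p^{-2}\|M\|_1^2+2\|M\|_2^2$. Since $\|M\|_1\le p\|M\|_{3/2}$ and $\|M\|_2\le\|M\|_{3/2}$, the claim follows.

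*Step 2.* Regard each $c\in\bar V$ as a subset of $V$, and set
$$m_t(c)=\Big(\sum_{C\in V/B_t}\nu(C\cap c)^{3/2}\Big)^{2/3}=\Big(\sum_{v\in c}\nu(v)\,\nu(v+\mathfrak b_t)^{1/2}\Big)^{2/3}.$$
Apply Minkowski's inequality to the cosets $C$ lying above each line $L\in\bar V/\ell_t$. This gives $\mathbb E_tS(B_t)\le Q(m)$. Moreover $m_t\le m'+m_t''$, where
$$m'(c)^{3/2}=\sum_{v\in c}\nu(v)^{3/2},\qquad m_t''(c)^{3/2}=\sum_{v\in c}\nu(v)\,\nu\big((v+\mathfrak b_t)\setminus\{v\}\big)^{1/2}.$$

For $m'$, use (3.1) with $M=m'$. As $\|m'\|_1\le\nu(V)$, we get
$$Q(m')\le\sqrt3\,S(V)^{1/3}S(0)^{2/3}.$$
For $m''$, Cauchy–Schwarz and (P1) give
$$\mathbb E_t\,m_t''(c)^3\le\nu(c)\sum_{v\in c}\nu(v)\,\mathbb E_t\,\nu\big((v+\mathfrak b_t)\setminus\{v\}\big)\le\frac2p\,\nu(c)^3.$$
So (3.1), with $M(c)=(2/p)^{1/3}\nu(c)$, gives
$$Q(m'')\le\sqrt{6/p}\;S(V)^{1/3}S(pV)^{2/3}.$$
Finally $Q(m)\le\sqrt2\,(Q(m')+Q(m''))$. ∎

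### 3.2. One step of the diagonal walk

Let $G\times G$ act measurably on the right on a probability space $Y$, preserving the measure. Call a function on $Y$ **$\Delta K$-invariant** if it is invariant under $\Delta(k)$ for all $k\in K$. For a bounded function $F$ and a compact open subgroup $B\subset G$, put
$$P_BF(\xi)=\mathbb E_{b\in B}F(\xi(1,b)),\qquad TF(\xi)=\mathbb E_{k\in K}F(\xi\Delta(k\varpi)).$$
The function $TF$ is $\Delta K$-invariant. On $\Delta K$-invariant functions $T$ is self-adjoint, because $K\varpi K=K\varpi^{-1}K$. Write
$$P_r=P_{K_r},\qquad\|F\|_{[r]}=\|P_rF\|_{L^{3/2}(Y)}.$$
For $F\ge0$ we have
$$\|F\|_{[r]}\le\|F\|_{[r+1]}\le p\,\|F\|_{[r]}.\tag{3.2}$$
The first inequality is Jensen's. The second follows from $P_{r+1}F\le p^3P_rF$ and $\int P_{r+1}F\cdot(P_rF)^{1/2}=\int(P_rF)^{3/2}$.

**Lemma 3.2.** *If $F\ge0$ is bounded and $\Delta K$-invariant, and $r\ge3$, then*
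$$\|TF\|_{[r]}\le4\,\|F\|_{[r-1]}^{1/3}\max\Big(p^{-1/3}\|F\|_{[r+1]}^{2/3},\ \|F\|_{[r]}^{2/3}\Big).$$

*Proof.* Put $B=\varpi^{-1}K_r\varpi$, so that $K_{r+1}\subset B\subset K_{r-1}$. Since $K_r$ is normal in $K$, we have $P_rTF=TP_BF$. Hence $\|TF\|_{[r]}\le\|P_BF\|_{3/2}$.

The $\Delta K$-invariance of $F$ gives $P_{kBk^{-1}}F(\xi)=P_BF(\xi\Delta(k))$ for $k\in K$. So the last norm is unchanged when $B$ is replaced by $k_tBk_t^{-1}$.

As $r\ge3$, the map $1+p^{r-1}Z\mapsto Z$ identifies $K_{r-1}/K_{r+1}$ with $V$, and $k_tBk_t^{-1}/K_{r+1}$ with $B_t$. For $\xi\in Y$ put $\nu_\xi(v)=P_{r+1}F(\xi(1,v))$, and define $S_\xi$ from $\nu_\xi$ as in Lemma 3.1. If $B'\subset V$ is a subgroup with preimage $\widetilde B'\subset K_{r-1}$, invariance of the measure gives
$$\int_YS_\xi(B')\,d\xi=p^6|B'|^{1/2}\,\|P_{\widetilde B'}F\|_{3/2}^{3/2}.$$
Integrate Lemma 3.1 over $\xi$ and use Hölder's inequality. After cancelling $p^6$ we get
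$$p^{3/2}\|P_BF\|_{3/2}^{3/2}\le4p\,\|F\|_{[r-1]}^{1/2}\big(\|F\|_{[r+1]}+p^{1/2}\|F\|_{[r]}\big),$$
which implies the lemma. ∎

### 3.3. Iteration

The next proposition turns a saving of $p^j$ at an arbitrarily fine level $R$ into an almost optimal bound at level $j$.

**Proposition 3.3.** *For integers $R\ge j\ge3$ there is $m_0=m_0(j,R)$ with the following property. Suppose that $F\ge0$ is bounded and $\Delta K$-invariant, and that for some $L>0$,*
$$\|F\|_{[R]}\le Lp^{R-j},\qquad\|T^mF\|_{[0]}\le L\quad\text{for all }m\ge0.$$
*Then $\|T^mF\|_{[j]}\le4^mLp^3$ for all $m\ge m_0$.*

*Proof.* On functions $s:\{2,3,\dots\}\to\mathbb R$ define an order-preserving map $\Psi$ by $(\Psi s)(2)=2$ and
$$(\Psi s)(r)=\tfrac13s(r-1)+\max\big(\tfrac23s(r+1)-\tfrac13,\ \tfrac23s(r)\big)\qquad(r\ge3).$$
For $x\in\mathbb Z$ let $\psi(x)=0$ if $x\le0$, and $\psi(x)=x-1+2^{-x}$ if $x\ge0$. This function is nondecreasing, and
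$$\tfrac13\psi(x-1)+\tfrac23\psi(x+1)-\tfrac13\le\psi(x),$$
with equality for $x\ge0$. Define
$$s_*(r)=2+\psi(r-j),\qquad s_0(2)=2,\qquad s_0(r)=2+R-j+\psi(r-R)\quad(r\ge3).$$
Then $\Psi s_*\le s_*$ and $\Psi s_0\le s_0$. Also $s_0(r)-s_*(r)\to0$ as $r\to\infty$.

Put $s_m=\Psi^ms_0$. We claim that
$$\|T^mF\|_{[r]}\le4^mLp^{s_m(r)}\qquad(r\ge2,\ m\ge0).\tag{3.3}$$
For $r=2$ this follows from (3.2) and the second hypothesis. For $m=0$ and $r\ge3$ it follows from (3.2) and the first hypothesis, because $s_0(r)\ge\max(r,R)-j$. Lemma 3.2 gives the induction step.

The functions $s_m$ decrease with $m$ and are at least $2$. They therefore converge pointwise to some $s_\infty$ with $\Psi s_\infty=s_\infty$. We show that $s_\infty\le s_*$.

The difference $s_\infty-s_*$ vanishes at $r=2$ and has nonpositive upper limit at infinity. If it were positive somewhere, it would attain a maximum $\delta>0$, and there would be a least $r\ge3$ at which it does so. Then $s_\infty\le s_*+\delta$ everywhere, with strict inequality at $r-1$. Hence
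$$s_\infty(r)=(\Psi s_\infty)(r)<(\Psi s_*)(r)+\delta\le s_*(r)+\delta,$$
a contradiction.

Thus $s_\infty(j)\le2$, and so $s_m(j)\le3$ for $m\ge m_0(j,R)$. Now apply (3.3). ∎

## 4. Decorrelation

For $\eta\in\mathbb Z_p^\times$ and $y>0$ put
$$\rho(\eta,y)=\mathbb E_{b\in\mathbb Z_p}\ y^2f\Big(\frac bq+iy\Big)\overline{f\Big(\frac{\eta b}q+iy\Big)}.$$

**Proposition 4.1.** *For each $R>56$ there is $k_*=k_*(R)$ with the following property. If $n\ge k_*$, if $\eta$ is $(56,R)$-generic, and if $(q\sqrt N)^{-1}\le y\le p^{-k_*}$, then $\rho(\eta,y)\ll p^{-1}$.*

The proof occupies this section. We fix
$$j=18,\qquad k_*=4j+m_0(j,R).$$

### 4.1. The homogeneous space

Let $G_\infty=\mathrm{PGL}_2^+(\mathbb R)$. Let $\Gamma$ be the group of matrices in $\mathrm{GL}_2(\mathbb Z[1/p])$ with positive determinant and lower left entry divisible by $N$, modulo scalars. It is discrete in $G_\infty\times G$. Put
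$$X=\Gamma\backslash(G_\infty\times G),\qquad Y=X\times X.$$
Since $G=\Gamma K$ and $\Gamma\cap K=\Gamma_0(N)/\{\pm1\}$, we have $X/K=X_0:=\Gamma_0(N)\backslash G_\infty$. Normalize Haar measures so that $K$ and $X_0$ have volume $1$. Then $Y$ is a probability space, and §3 applies to it.

Write $(f|g)(\tau)=\det(g)(c\tau+d)^{-2}f(g\tau)$, where $(c,d)$ is the bottom row of $g$. The bounded function $\phi(g)=(f|g)(i)$ on $X_0$ defines a $K$-invariant function on $X$. It satisfies
$$\sum_{gK\subset K\varpi K}\phi(xg)=a_p\phi(x).\tag{4.1}$$

Put $\Phi=\phi\otimes\bar\phi$, and define an operator on functions on $Y$ by
$$UF(\xi)=\mathbb E_{z\in\mathbb Z_p}F(\xi\Delta(u(z)\varpi)).$$
Then $U^kF(\xi)=\mathbb E_{z\in\mathbb Z_p}F(\xi\Delta(u(z)\varpi^k))$. The operator $U$ averages over $p$ of the $p+1$ cosets in $K\varpi K/K$. Hence
$$U^kF\le(1+1/p)^k\,T^kF\quad\text{for $\Delta K$-invariant }F\ge0.\tag{4.2}$$

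Write $y=y_0p^{-k}$ with $k_*\le k\le n$ and $N^{-1/2}\le y_0\le p$. Let $g_0=\mathrm{diag}(y_0,1)\in G_\infty$. For $t\in\mathbb Q_p$,
$$\phi\big(\Gamma(g_0,u(t)\varpi^k)\big)=y\,f(-t/p^k+iy).$$
Indeed, both sides depend only on $t$ modulo $p^k\mathbb Z_p$, so we may take $t\in\mathbb Z[1/p]$. Then $u(t)\varpi^k\in\Gamma$, and we move it to the real place.

Substitute $t=-bp^{k-n}$, and split $p^{k-n}\mathbb Z_p$ into cosets $t_1+\mathbb Z_p$ with $t_1\in\mathbb Z[1/p]\cap[0,1)$. For each coset write $\eta t_1=t_2+w$, with $t_2\in\mathbb Z[1/p]\cap[0,1)$ and $w\in\mathbb Z_p$. This expresses $\rho(\eta,y)$ as an average of values $U^k\Phi(\xi_0)$, where
$$\xi_0=\big(\Gamma(g_1,1),\ \Gamma(g_2,\kappa)\big),\qquad g_l=u(-t_l)g_0,\qquad\kappa=\begin{pmatrix}\eta&w\\0&1\end{pmatrix}.$$
It suffices to prove $U^k\Phi(\xi_0)\ll p^{-1}$ uniformly for such $\xi_0$.

### 4.2. The test function

Let $c(g)=\int_X\phi(xg)\overline{\phi(x)}\,dx$ and $c_m=c(\varpi^m)$. The function $c$ is bi-$K$-invariant, and (4.1) gives
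$$(p+1)c_1=a_pc_0,\qquad pc_{m+1}+c_{m-1}=a_pc_m\quad(m\ge1).$$
Since $|a_p|\le2\sqrt p$, induction gives $|c_m|\le3^mp^{-m/2}c_0$. Also $u(t)\in K\varpi^{2h}K$ when $|t|_p=p^h\ge1$. Therefore
$$\|U^j\Phi\|_2^2=\mathbb E_{z\in\mathbb Z_p}\big|c(u(z/p^j))\big|^2\ll\sum_{h=0}^jp^{h-j}p^{-2h}\ll p^{-j}.$$

Define $W(\xi)=\mathbb E_{g\in K}|U^j\Phi(\xi\Delta(g))|$. As $\Phi$ is bounded,
$$\|W\|_3\le\|U^j\Phi\|_3\ll p^{-j/3}.\tag{4.3}$$

The cosets $u(z)\varpi^jK$, for $z\in\mathbb Z_p$, are fixed by $K_j$. They are permuted by the subgroup of $K$ of matrices that are upper triangular modulo $p$, which has index $p+1$. Hence $W$ is $\Delta K$-invariant, and
$$P_jW=W,\qquad|U^j\Phi|\le(p+1)W.\tag{4.4}$$

Let $\mathbb D=\{h\in G_\infty:\mathrm{dist}(hi,i)\le1\}$, using hyperbolic distance. Let $\mathcal D$ be the operator on functions on $Y$ that averages right translates over $\mathbb D\times\mathbb D$. It commutes with the action of $G\times G$.

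We have $\phi(gh)=J(h)\,(f|g)(hi)$, where $J(h)$ is independent of $g$ and $|J(h)|=\mathrm{Im}(hi)\gg1$ on $\mathbb D$. The mean value property of the holomorphic function $f|g$ gives
$$\phi(x)=\mathbb E_{h\in\mathbb D}\,\phi(xh)J(h)^{-1}\qquad(x\in X).$$
Applying this in both variables gives $|U^j\Phi|\ll\mathcal D|U^j\Phi|$. Consequently
$$W\ll\mathcal DW\quad\text{pointwise}.\tag{4.5}$$

### 4.3. The initial density

For $M\ge1$ let $\mathcal K_M=\{(k_1,k_2)\in K\times K:k_1^{-1}k_2\in K_M\}$. This is a group of volume at least $p^{-3M}$. Put
$$\Sigma_M=(\mathbb D\times\mathbb D)\times\bigsqcup_{z\bmod p^{3j}}\Delta\big(u(z)\varpi^{3j}\big)\mathcal K_M\ \subset\ G_\infty^2\times G^2 .$$

Take $M=R+k$, and let $F$ be the probability density on $Y$ of the point $\xi_0s$, with $s$ uniform in $\Sigma_M$. Then $F$ is bounded and $\Delta K$-invariant. For every bounded $\mathcal K_M$-invariant function $W'$,
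$$\int_YW'F=\mathcal DU^{3j}W'(\xi_0).\tag{4.6}$$
We now check the two hypotheses of Proposition 3.3. Only the first uses genericity.

**Lemma 4.2.** $\|F\|_{[R]}\ll p^{R-j}$.

*Proof.* The function $P_RF$ is the density of $\xi_0s$ with $s$ uniform in $\Sigma_R$. We show that $s\mapsto\xi_0s$ is injective on $\Sigma_R$. This gives $P_RF\le\mathrm{vol}(\Sigma_R)^{-1}\ll p^{3R-3j}$, and the lemma follows because $\int P_RF=1$.

Suppose that two points of $\Sigma_R$ have the same image. They are related by a pair $\gamma_1,\gamma_2\in\Gamma$ satisfying
$$\gamma_l\in g_l\,\mathbb D\,\mathbb D^{-1}g_l^{-1}\qquad(l=1,2)\tag{4.7}$$
at the real place, and
$$(\sigma_1,\sigma_2):=\big(\beta'^{-1}\gamma_1\beta,\ \beta'^{-1}\kappa^{-1}\gamma_2\kappa\beta\big)\in\mathcal K_R$$
at $p$. Here $\beta$ and $\beta'$ have the form $u(z)\varpi^{3j}$ with $z\in\mathbb Z_p$. We must show that $\gamma_1=\gamma_2=1$.

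The determinants of the $\gamma_l$ have even valuation, so we may represent $\gamma_l$ by a matrix in $\mathrm{SL}_2(\mathbb Z[1/p])$. Then $\sigma_1,\sigma_2\in\mathrm{SL}_2(\mathbb Z_p)$ and $\sigma_1\equiv\pm\sigma_2\pmod{p^R}$. Change the sign of $\gamma_2$, if necessary, to make this sign $+$.

Since $p^{3j}\beta^{-1}$ is $p$-integral and $3j=54$, the matrices
$$M_l=p^{54}\gamma_l=\begin{pmatrix}A_l&B_l\\C_l&D_l\end{pmatrix}$$
have integer entries and satisfy
$$\kappa M_1\equiv M_2\kappa\pmod{p^R}.\tag{4.8}$$
By (4.7), $\gamma_l$ has entries $O(p)$ and trace $O(1)$. For large $p$, the entries of $M_l$ are therefore at most $p^{56}$ in absolute value.

The lower left entry of (4.8) reads $C_1\equiv\eta C_2$. By genericity, $C_1=C_2=0$. The diagonal of $\gamma_l$ is then $\pm(p^h,p^{-h})$ for some $h\in\mathbb Z$, and the trace bound forces $h=0$. So $A_l=D_l=\pm p^{54}$.

The lower right entry of (4.8) shows that the two signs agree. The upper right entry, $\eta B_1+wD_1\equiv wA_2+B_2$, now becomes $B_2\equiv\eta B_1$. By genericity, $B_1=B_2=0$. Thus both $\gamma_l$ are trivial in $\Gamma$. ∎

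**Lemma 4.3.** $\|T^mF\|_{[0]}\ll p$, *uniformly in $m\ge0$.*

*Proof.* For $x=\Gamma_0(N)g\in X_0$ let $\mathrm{ht}(x)=\max_{\gamma\in\mathrm{SL}_2(\mathbb Z)}\mathrm{Im}(\gamma gi)$. Then $\mathrm{ht}^{1/2}$ is integrable on $X_0$, and $\mathrm{ht}(g_l)\ll p$.

Let $\omega(x,\cdot)$ be the density on $X_0$ of $xh$, with $h$ uniform in $\mathbb D$. This kernel is symmetric. The number of elements of $\mathrm{SL}_2(\mathbb Z)$ that move $gi$ by a distance at most $2$ is $O(\mathrm{ht}(x))$. Hence
$$\omega(x,x')\ll\min(\mathrm{ht}(x),\mathrm{ht}(x')).$$

The function $T^mF$ is the density of a random point $\xi_0(h_1,h_2)g$. Here $h_1,h_2$ are uniform in $\mathbb D$, $g$ is a random element of $G\times G$, and the three are independent. The image of this point in $X_0\times X_0$ has density $F_0=P_0T^mF$. So $F_0(x_1,x_2)$ is an average of products $\omega(x_1',x_1)\,\omega(x_2',x_2)$. If $F^{(1)},F^{(2)}$ are the marginal densities, it follows that
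$$F_0(x_1,x_2)\ll F^{(1)}(x_1)\,\mathrm{ht}(x_2).$$

Let $\chi\ge0$ be a bounded function on $X_0$, viewed on $Y$ through the $l$th factor. The operator $T$ preserves this class of functions, and preserves integrals. By (4.6) and (4.2),
$$\int_{X_0}\chi F^{(l)}=\mathcal DU^{3j}T^m\chi(\xi_0)\ll\mathcal DT^{3j+m}\chi(\xi_0)\ll\mathrm{ht}(g_l)\int_{X_0}\chi .$$
Thus $F^{(l)}\ll p$, uniformly in $m$. Finally,
$$\int F_0^{3/2}\ll p^{1/2}\int F_0(x_1,x_2)\,\mathrm{ht}(x_2)^{1/2}=p^{1/2}\int_{X_0}F^{(2)}\,\mathrm{ht}^{1/2}\ll p^{3/2}.\qquad∎$$

### 4.4. Proof of Proposition 4.1

Put $m=k-4j$, so that $m_0(j,R)\le m\le n$. By (4.4), (4.2) and (4.5),
$$|U^k\Phi(\xi_0)|\le(p+1)\,U^{3j}U^mW(\xi_0)\ll p\,\mathcal DU^{3j}T^mW(\xi_0).$$
Since $\varpi^{-1}K_{r+1}\varpi\subset K_r$, the function $T^mW$ is invariant under $\mathcal K_{j+m}\supset\mathcal K_M$. By (4.6) and self-adjointness,
$$\mathcal DU^{3j}T^mW(\xi_0)=\int_YT^mW\cdot F=\int_YW\cdot P_jT^mF\le\|W\|_3\,\|T^mF\|_{[j]}.$$
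By Lemmas 4.2 and 4.3, Proposition 3.3 applies with $L\ll p$. It gives $\|T^mF\|_{[j]}\ll p^4$. Together with (4.3), this yields
$$U^k\Phi(\xi_0)\ll p^{5-j/3}=p^{-1}.\qquad∎$$

## 5. Proof of Theorem D

For $b\in\mathbb Z_p^\times$ put $b^*=-(Nb)^{-1}$. There is a sign $w_f$, depending only on $f$, such that
$$y\,f\Big(\frac bq+iy\Big)=w_f\,y^*f\Big(\frac{b^*}q+iy^*\Big),\qquad y^*=\frac1{Nq^2y}.\tag{5.1}$$
To see this, take integer representatives of $b,b^*$ modulo $q$ and apply the Atkin–Lehner matrix
$$\begin{pmatrix}Nb^*&-(1+Nbb^*)/q\\Nq&-Nb\end{pmatrix},$$
which has determinant $N$.

Define $\sigma(y)\ge0$ by
$$\sigma(y)^2=\mathbb E_{b\in\mathbb Z_p^\times}\Big|\sum_{\eta\in H}y\,f\Big(\frac{\eta b}q+iy\Big)\Big|^2.$$
The map $b\mapsto b^*$ preserves the measure and permutes the cosets of $H$. So $\sigma(y)=\sigma(y^*)$. Extending the average to $\mathbb Z_p$ and expanding the square gives
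$$\sigma(y)^2\le p\sum_{\eta\in H}|\rho(\eta,y)|.\tag{5.2}$$

Given $\varepsilon$, choose in turn
$$R=R_0(56,\varepsilon/2),\qquad k_*=k_*(R),\qquad n_1=R_0(k_*+1,\varepsilon/2),$$
and let $n\ge n_1$. Call $\eta\in H$ *good* if it is both $(56,R)$-generic and $(k_*+1,n)$-generic. By Lemma 2.1, only $O(p^{\varepsilon/2})$ elements are not good. For these we use the bound $\rho(\eta,y)\ll e^{-y}$, which holds because $f$ is a cusp form.

For good $\eta$ we claim that
$$\rho(\eta,y)\ll p^{-1}e^{-y}\qquad\big(y\ge(q\sqrt N)^{-1}\big).$$
If $y\le p^{-k_*}$, this is Proposition 4.1. If $y>p^{-k_*}$, use the Fourier expansion
$$\rho(\eta,y)=y^2\sum_{m_1\equiv\eta m_2\ (\mathrm{mod}\ q)}a_{m_1}a_{m_2}e^{-2\pi(m_1+m_2)y}.$$
By genericity, every term has $m_1+m_2>p^{k_*+1}$, and so $(m_1+m_2)y>p$. Since $|a_m|\le2m$,
$$\rho(\eta,y)\ll e^{-\pi p}\,y^2\Big(\sum_{m\ge1}me^{-\pi my}\Big)^2\ll e^{-\pi p}p^{2k_*}e^{-y}.$$
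This proves the claim.

Now (5.2) gives $\sigma(y)^2\ll p^{1+\varepsilon/2}e^{-y}$ for $y\ge(q\sqrt N)^{-1}$. By Minkowski's inequality and the symmetry of $\sigma$,
$$\big(\mathbb E_b\Theta_n(b)^2\big)^{1/2}\le4\pi\int_{(q\sqrt N)^{-1}}^\infty\sigma(y)\frac{dy}y\ll p^{1/2+\varepsilon/4}\log q.$$
This proves the first assertion.

A character $\chi$ of conductor $q$ and $p$-power order is trivial on $H$. Birch's formula [MTT, I.8] gives
$$|\mathbb E_b\,\chi(b)\Theta_n(b)|=p\,q^{-1/2}|L(E,\bar\chi,1)|.$$
There are $p^{n-2}(p-1)$ such characters, so the second assertion follows from Bessel's inequality. ∎

## 6. Proof of Theorem C

For a function $g$ on $\mathbb Z_p^\times$ and $c\in\mathbb Z_p^\times$, put
$$\widehat g(c)=\mathbb E_{b\in\mathbb Z_p^\times}\,g(b)\,e(-cb/q).$$
We first find a large Fourier coefficient of $\Theta_n$. Small integers might be congruent to roots of unity modulo high powers of $p$. As in Chinta [Chi], a mollifier removes their contribution.

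**Lemma 6.1.** *For $0<\varepsilon<1$ there is $n_2(\varepsilon)$ such that, for $n\ge n_2(\varepsilon)$ and large $p$, some $c\in\mathbb Z_p^\times$ satisfies $|\widehat\Theta_n(c)|\gg p^{-\varepsilon}$.*

*Proof.* Take $n_2=\max(30,\,R_0(3,\varepsilon/3)+1)$. Split the integral defining $\langle b/q\rangle$ at a height $y_1$ and use (5.1):
$$\Big\langle\frac bq\Big\rangle=\sum_{m\ge1}\frac{a_m}m\,e\Big(\frac{mb}q\Big)e^{-2\pi my_1}+w_f\sum_{m\ge1}\frac{a_m}m\,e\Big(\frac{mb^*}q\Big)e^{-2\pi m/(Nq^2y_1)}.$$
Let $1\le k\le p^\varepsilon$ be an integer. We compute $\widehat\Theta_n(k^{-1})$ using $y_1=kq^{-3/2}$.

In the second sum, the average over $b$ produces normalized Kloosterman sums with one argument a unit. These are $O(q^{-1/2})$ by the Weil–Estermann bound. As $a_m/m\ll m^{-2/5}$, the second sum contributes
$$\ll p\,q^{-1/2}(kq^{1/2})^{3/5}\ll p^2q^{-1/5}.$$
Hence
$$\widehat\Theta_n(k^{-1})=\sum_{m\ge1}\frac{a_m}m\,v(mk)\,e^{-2\pi mk/q^{3/2}}+O(p^2q^{-1/5}),$$
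where
$$v(l)=\sum_{\eta\in H}\mathbb E_{b\in\mathbb Z_p^\times}\,e\big((l\eta-1)b/q\big).$$
The inner average is a normalized Ramanujan sum, and vanishes unless $l\eta\equiv1\pmod{p^{n-1}}$. Thus $v(1)=1$ and $|v(l)|\le1$. Moreover $v(l)=0$ unless $l$ is congruent modulo $p^{n-1}$ to an element of $H$.

Write $L(E,s)^{-1}=\sum_k a_k'k^{-s}$. The Euler product gives $|a_k'|\le d(k)\sqrt k$. Put
$$\beta_l=\sum_{k\mid l,\ k\le p^\varepsilon}a_k'\,a_{l/k}.$$
Then $\beta_1=1$, $\beta_l=0$ for $1<l\le p^\varepsilon$, and $\beta_l/l\ll l^{-2/5}$. Therefore
$$\sum_{k\le p^\varepsilon}\frac{a_k'}k\,\widehat\Theta_n(k^{-1})=1+O\Big(\sum_{l>p^\varepsilon}|v(l)|\,l^{-2/5}e^{-2\pi l/q^{3/2}}\Big)+O(p^3q^{-1/5}).\tag{6.1}$$

If $l\le p^3$ and $v(l)\ne0$, the element of $H$ congruent to $l$ is not $(3,n-1)$-generic, and it determines $l$. By Lemma 2.1, these terms contribute $O(p^{\varepsilon/3-2\varepsilon/5})$.

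The terms with $l>p^3$ lie in $p-1$ progressions of difference $q/p$. By comparison with an integral, each progression contributes $O(p^{-6/5}+p\,q^{-1/10})$.

Since $n\ge30$, the right side of (6.1) is $1+o(1)$ as $p\to\infty$. As $\sum_{k\le p^\varepsilon}|a_k'|/k\ll p^\varepsilon$, the lemma follows. ∎

We also need the fourth moment bound of Heath-Brown and Konyagin [HK] for Heilbronn's exponential sum. The image of $H$ modulo $p^2$ is the group of $p$th powers of units, and their bound says that
$$\#\{(\eta_1,\dots,\eta_4)\in H^4:\eta_1+\eta_2\equiv\eta_3+\eta_4\ (\mathrm{mod}\ p^2)\}\ll p^{5/2}.$$
For $n\ge2$, a solution modulo $q$ is a solution modulo $p^2$. By orthogonality, the Gauss period $\mathcal G(b)=\sum_{\eta\in H}e(\eta b/q)$ therefore satisfies
$$\mathbb E_{b\in\mathbb Z_p^\times}|\mathcal G(b)|^4\ll p^{5/2}.\tag{6.2}$$

*Proof of Theorem C.* Put $\varepsilon=1/20$ and $n_0=\max(n_1(\varepsilon),n_2(\varepsilon))$. Let $n\ge n_0$. Suppose that $\theta_n(b)\equiv r\pmod p$ for all $b$, where $r$ is an integer with $|r|<p/2$. Then
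$$g(b)=\frac{\theta_n(b)-r}p$$
is integer-valued and $H$-invariant, and $|g(b)|\le2|\theta_n(b)|/p$. By integrality and Theorem D,
$$\mathbb E_b|g(b)|^{4/3}\le\mathbb E_b\,g(b)^2\ll p^{-1+\varepsilon}.\tag{6.3}$$

Take $c$ from Lemma 6.1. Constant functions have Fourier coefficient zero at $c$, since $n\ge2$. Thus $|\widehat g(c)|\gg p^{-1-\varepsilon}$. Using $H$-invariance, Hölder's inequality, (6.2) and (6.3), we obtain
$$p^{-\varepsilon}\ll(p-1)|\widehat g(c)|=\big|\mathbb E_b\,g(b)\overline{\mathcal G(cb)}\big|\ll\big(p^{-1+\varepsilon}\big)^{3/4}p^{5/8}.$$
This reads $p^{-4/80}\ll p^{-7/80}$, which is false for large $p$. ∎

## 7. Proofs of Theorem A and Corollary B

Assume that $p\nmid6ND$, and that $p$ is large enough for Theorem C to hold with $n=n_0$ and with $n=n_0+1$.

Identify $\mathrm{Gal}(\mathbb Q_{n-1}/\mathbb Q)$ with $(\mathbb Z/p^n)^\times/H$, and write $[b]$ for the class of $b$. Let $\gamma$ be a topological generator of $\mathrm{Gal}(\mathbb Q_\infty/\mathbb Q)$. Then
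$$\mathbb F_p[\mathrm{Gal}(\mathbb Q_{n-1}/\mathbb Q)]=\Lambda/\big(p,(\gamma-1)^{p^{n-1}}\big).\tag{7.1}$$
An element of $\Lambda$ with nonzero image in this ring has $\mu=0$ and $\lambda<p^{n-1}$.

**Ordinary primes.** Let $\alpha$ be the unit root of $x^2-a_px+p$. By its construction [MTT, I.10], $L_p$ lies in $\Lambda$. For $n\ge1$, its image in $\mathbb Z_p[\mathrm{Gal}(\mathbb Q_{n-1}/\mathbb Q)]$ is
$$\frac1{D\alpha^n}\sum_b\big(\theta_n(b)-\alpha^{-1}\theta_{n-1}(b)\big)[b].$$
If this vanished modulo $p$ for $n=n_0$, it would vanish modulo $p$ for all $1\le n\le n_0$. We would then have $\theta_{n_0}(b)\equiv\alpha^{-n_0}\theta_0(b)\pmod p$ for all $b$. But $\theta_0$ is constant, which contradicts Theorem C. Hence $\mu(L_p)=0$ and $\lambda(L_p)<p^{n_0}$.

**Supersingular primes.** Here $a_p=0$. The modular symbols are $p$-integral, and $L_p^\pm\in\Lambda$ [Po, Thm. 5.6]. By [Po, Prop. 6.18], the Mazur–Tate element
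$$D^{-1}\sum_b\theta_n(b)[b]$$
is the image of a $\Lambda$-multiple of $L_p^+$ for one parity of $n$, and of $L_p^-$ for the other. By Theorem C, it is nonzero in (7.1) for $n=n_0$ and for $n=n_0+1$. Hence $\mu(L_p^\pm)=0$ and $\lambda(L_p^\pm)<p^{n_0}$ for both signs.

**Selmer groups.** We use the known divisibility in the main conjecture: $\mathfrak X_p$ (respectively $\mathfrak X_p^\pm$) is a finitely generated torsion $\Lambda$-module whose characteristic ideal contains $L_p$ (respectively $L_p^\pm$, with matching sign conventions). This holds for all large $p$:

- Without complex multiplication, it is due to Kato [Ka, Thm. 17.4] and Kobayashi [Ko, Thms. 1.2 and 1.3] when the Galois representation on $T_pE$ has image $\mathrm{GL}_2(\mathbb Z_p)$. By Serre [Se], that is the case for all large $p$.
- With complex multiplication, it is due to Rubin [Ru, Thm. 12.3] at ordinary primes, and to Pollack and Rubin [PoR] at supersingular primes.

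The algebraic $\mu$- and $\lambda$-invariants are therefore at most the analytic ones. This proves Theorem A, with $C=n_0$. ∎

*Proof of Corollary B.* By Theorem A, the modules $\mathfrak X_p$ or $\mathfrak X_p^\pm$ are finitely generated over $\mathbb Z_p$. The dual fine Selmer group is a quotient of each of them, which gives (1).

For large $p$ we have $E(\mathbb Q)[p]=0$, and hence $E(\mathbb Q_\infty)[p]=0$. So $\mathrm{Sel}_{p^\infty}(E/\mathbb Q_m)$ embeds in $\mathrm{Sel}_{p^\infty}(E/\mathbb Q_\infty)$. At an ordinary prime, the dual of $\text{Ш}(E/\mathbb Q_m)[p^\infty]$ is thus a subquotient of $\mathfrak X_p$. Its number of generators over $\mathbb Z_p$ is therefore bounded independently of $m$, which gives (2).

Under the finiteness hypothesis of (3), one has $e_m=\mu(\mathfrak X_p)p^m+O(m)$ at ordinary primes [Gr, Thm. 1.10]. At supersingular primes, [Ko, Thm. 1.4] gives
$$e_m-e_{m-1}=\frac{p^m}{p+1}+\mu(\mathfrak X_p^\pm)\,(p^m-p^{m-1})+O(1),$$
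with the sign determined by the parity of $m$. Substituting $\mu=0$, and summing over $m$ in the second case, proves (3). ∎

## References

[BBMM] V. Blomer, A. Burungale, Ph. Michel, J.-H. Min, *Generation of Hecke fields by squares of cyclotomic twists of modular L-values*, arXiv:2503.15040.

[BH] T. Bénard, W. He, *Multislicing and effective equidistribution for random walks on some homogeneous spaces*, preprint, 2024.

[BKS] J. Bourgain, S. Konyagin, I. Shparlinski, *Product sets of rationals, multiplicative translates of subgroups in residue rings, and fixed points of the discrete logarithm*, Int. Math. Res. Not. (2008).

[BM] V. Blomer, Ph. Michel, *The unipotent mixing conjecture*, arXiv:2305.02287.

[Cha] A. Chakravarthy, *The Iwasawa μ-invariants of elliptic curves over* $\mathbb Q$, arXiv:2408.07826.

[Chi] G. Chinta, *Analytic ranks of elliptic curves over cyclotomic fields*, J. Reine Angew. Math. 544 (2002), 13–24.

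[Ci] J. Cilleruelo, *A note on product sets of rationals*, Int. J. Number Theory 12 (2016).

[CS] J. Coates, R. Sujatha, *Fine Selmer groups of elliptic curves over p-adic Lie extensions*, Math. Ann. 331 (2005), 809–839.

[DD] T. Dokchitser, V. Dokchitser, *Growth of Ш in towers for isogenous curves*, Compos. Math. 151 (2015).

[FW] B. Ferrero, L. Washington, *The Iwasawa invariant $\mu_p$ vanishes for abelian number fields*, Ann. of Math. 109 (1979), 377–395.

[GL] R. Gajek-Leonard, *A bound on the μ-invariants of supersingular elliptic curves*, arXiv:2409.18021.

[Gr] R. Greenberg, *Iwasawa theory for elliptic curves*, Lecture Notes in Math. 1716 (1999), 51–144.

[GV] R. Greenberg, V. Vatsal, *On the Iwasawa invariants of elliptic curves*, Invent. Math. 142 (2000), 17–63.

[HK] D. R. Heath-Brown, S. Konyagin, *New bounds for Gauss sums derived from kth powers, and for Heilbronn's exponential sum*, Q. J. Math. 51 (2000), 221–235.

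[Ka] K. Kato, *p-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004), 117–290.

[Ko] S. Kobayashi, *Iwasawa theory for elliptic curves at supersingular primes*, Invent. Math. 152 (2003), 1–36.

[Ku] M. Kurihara, *On the Tate–Shafarevich groups over cyclotomic fields of an elliptic curve with supersingular reduction I*, Invent. Math. 149 (2002), 195–224.

[LMW] E. Lindenstrauss, A. Mohammadi, Z. Wang, *Effective equidistribution for some one parameter unipotent flows*, arXiv:2211.11099.

[LY] Z. Lin, M. Yin, *On Greenberg's conjecture for rational elliptic curves at Eisenstein primes*, arXiv:2609.40282.

[MTT] B. Mazur, J. Tate, J. Teitelbaum, *On p-adic analogues of the conjectures of Birch and Swinnerton-Dyer*, Invent. Math. 84 (1986), 1–48.

[Po] R. Pollack, *On the p-adic L-function of a modular form at a supersingular prime*, Duke Math. J. 118 (2003), 523–558.

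[PoR] R. Pollack, K. Rubin, *The main conjecture for CM elliptic curves at supersingular primes*, Ann. of Math. 159 (2004), 447–464.

[PR] B. Perrin-Riou, *Arithmétique des courbes elliptiques à réduction supersingulière en p*, Experiment. Math. 12 (2003), 155–186.

[Ru] K. Rubin, *The "main conjectures" of Iwasawa theory for imaginary quadratic fields*, Invent. Math. 103 (1991), 25–68.

[Se] J.-P. Serre, *Propriétés galoisiennes des points d'ordre fini des courbes elliptiques*, Invent. Math. 15 (1972), 259–331.

[Va] V. Vatsal, *Special values of anticyclotomic L-functions*, Duke Math. J. 116 (2003), 219–261.
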